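# Asymptotic completeness for the three-dimensional quadratic NLS in the critical weighted space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing equation $i\partial_tu+\frac12\Delta u=|u|u$ on $\mathbb R^3$ is globally well-posed and scatters for all data in the scaling-critical space $L^2(|x|\,dx)$. The wave operators are bijections of this space and are bi-Lipschitz on bounded sets. We assume no smallness, symmetry or a priori bound. This proves a conjecture of Guo, Shen, Wu and Yang.

## 1. Introduction

We study
$$i\partial_tu+\tfrac12\Delta u=|u|u,\qquad x\in\mathbb R^3.\tag{1.1}$$
Write $S(t)=e^{it\Delta/2}$, $\dot\Sigma^s=L^2(|x|^{2s}dx)$ and $\Sigma^s=L^2(\langle x\rangle^{2s}dx)$. The space $\dot\Sigma^{1/2}$ is critical for the scaling of (1.1), and no known conservation law controls its norm.

### Previous results

* **Above the critical weight.** Asymptotic completeness in $H^1\cap\Sigma^1$ is due to Cazenave–Weissler [2]; see also Nakanishi–Ozawa [11]. Scattering in the $L^2$ topology was proved for data in $H^1\cap\Sigma^1$ by Tsutsumi–Yajima [14], in $\Sigma^1$ by Hayashi–Ozawa [7], and in $\Sigma^s$ with $s>14/15$ by Shen–Wu [12].
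* **Local and conditional results in $\dot\Sigma^{1/2}$.** For the local and small-data theory, see [10, 11]. Killip, Masaki, Murphy and Visan [9] proved scattering under the assumption that $\|S(-t)u(t)\|_{\dot\Sigma^{1/2}}$ stays bounded.
* **Large radial initial data.** Shen and Wu [13] proved global existence for radial $u(0)\in\dot\Sigma^{1/2}$, without scattering.
* **Large radial final data.** Guo, Shen, Wu and Yang solved the final data problem near $t=+\infty$ [6, Theorem 1.2]. For radial $u_+\in\dot\Sigma^{1/2}$ they continued the solution to the open half-line $(0,\infty)$ [6, Theorem 1.5]. This does not reach $t=0$.

In [6, Remark 1.7] it is conjectured that the wave operators $\Omega_\pm:u_\pm\mapsto u(0)$ are well defined on $\dot\Sigma^{1/2}$ and onto. We prove this conjecture.

### The result

Call $\tilde u(t)=S(-t)u(t)$ the *profile* of $u$. A *solution* on an interval $I\subset[-\infty,\infty]$ is a function $u$ with $\tilde u\in C(I;\dot\Sigma^{1/2})$ that satisfies (1.1) in distributions at finite times $t\ne0$. At such times $u(t)\in L^3$. Equivalently, Duhamel's formula for $\tilde u$ holds, with improper integrals at $0$ and $\pm\infty$ that converge in $\dot\Sigma^{1/2}$; compare [9]. Continuity at $\pm\infty$ means that $u$ scatters to $u_\pm=\tilde u(\pm\infty)$.

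**Theorem 1.** Let $t_0\in[-\infty,\infty]$, $\varphi\in\dot\Sigma^{1/2}$ and $B=\|\varphi\|_{\dot\Sigma^{1/2}}$.

**(a)** There is a solution $u$ on $[-\infty,\infty]$ with $\tilde u(t_0)=\varphi$. Every solution with this datum on an interval containing $t_0$ is a restriction of $u$.

**(b)** The map $\varphi\mapsto\tilde u\in C([-\infty,\infty];\dot\Sigma^{1/2})$ is Lipschitz on bounded sets. Consequently $\Omega_\pm$ and the scattering operator $\Omega_+^{-1}\Omega_-$ are bijections of $\dot\Sigma^{1/2}$, and they and their inverses are Lipschitz on bounded sets.

**(c)** If $t_0\in[0,\infty]$, then, with an absolute constant $C$,
$$\int_0^\infty t^{1/2}\|u(t)\|_{L^6}^2\,dt\le Ce^{CB^2},\qquad \sup_{t\ge0}\|\tilde u(t)\|_{\dot\Sigma^{1/2}}\le B\exp\big(Ce^{CB^2}\big).$$

**(d)** If also $\varphi\in\dot\Sigma^s$ for some $s\in[0,1]$, then $\tilde u\in C([-\infty,\infty];\dot\Sigma^s)$. In particular, $\Omega_\pm$ are bijections of $\Sigma^s$ for every $s\in[\frac12,1]$.

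**(e)** For every $\varphi$ and every $s\in[0,\frac12]$, we have $\tilde u-u_+\in C((0,\infty];\dot\Sigma^s)$.

Theorem 1 contains [6, Theorem 1.5], removes its radial hypothesis, and continues the solution through $t=0$ to $t=-\infty$. It extends the global existence result of [13] to nonradial data and adds scattering. For (1.1), it shows that the hypothesis of [9] always holds, and it lowers the weight required for large-data scattering from $s>14/15$ to $s=1/2$. The exponent in (b) cannot be lowered: for $0<s<1/2$, the final data map is not uniformly continuous near the origin of $\dot\Sigma^s$ [6, Theorem 1.2].

### Method

As in [2, 6, 13, 14], we use the pseudo-conformal transform. We then reduce the theorem to a bound on one scalar function $m(t)$, which measures the transformed solution at the length scale $\sqrt t$.

In one time direction, we bound $m$ by an almost conserved mass. This is a time-dependent version of the splitting used in [6], which goes back to Bourgain [1].

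In the other direction, we use the pseudo-conformal energy of Ginibre–Velo [5]. We mollify it as in the $I$-method [3] and estimate the commutator in the manner of Constantin–E–Titi [4]. The main new step is to average the mollified energies over all scales below a moving cutoff. When the energy near the cutoff is small, the average is monotone. When it is not small, we halve the cutoff, which lowers the average by a fixed amount. The second alternative can therefore occur only boundedly many times.

The only external estimates we use are the dispersive and Strichartz estimates and standard Sobolev and Besov embeddings.

## 2. Preliminaries

Implicit constants are absolute, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^3)$. Put $F(z)=|z|z$. Its real derivative $F'$ satisfies $|F'(z)|\le2|z|$ and is globally Lipschitz.

### The pseudo-conformal transform

For $t>0$, let
$$U(t,x)=(it)^{-3/2}e^{i|x|^2/(2t)}\,\overline{u(1/t,x/t)},\qquad \tilde U(t)=S(-t)U(t).$$
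The explicit formula for $S(t)$ gives
$$\tilde U(t)=\mathcal F^{-1}\overline{\tilde u(1/t)},\tag{2.1}$$
and (1.1) becomes
$$i\partial_tU+\tfrac12\Delta U=t^{-1/2}F(U);\tag{2.2}$$
see [6, §2.2]. We work in $\dot H^{1/2}=\mathcal F^{-1}\dot\Sigma^{1/2}\subset L^3$.

A solution of (2.2) on $I\subset[0,\infty]$ is a function with $\tilde U\in C(I;\dot H^{1/2})$ that satisfies the equation for $0<t<\infty$. At those times $F(U)$ is continuous in $L^{3/2}\subset H^{-1}$, so the equation is equivalent to Duhamel's formula. Equation (2.2) is invariant under
$$U(t,x)\mapsto rU(r^2t,rx),\qquad r>0.\tag{2.3}$$

### Differences and mollification

Let $\delta_hf=f(\cdot+h)-f$ and $d\mu(h)=|h|^{-4}dh$. Then
$$\|f\|_{\dot H^{1/2}}^2=c\int\|\delta_hf\|_2^2\,d\mu(h).$$
For $\ell>0$ and $\rho(y)=(4\pi)^{-3/2}e^{-|y|^2/4}$, define
$$f_\ell=e^{\ell^2\Delta}f=\int\rho(y)f(\cdot+\ell y)\,dy,\qquad b_f(\ell)^2=\int\min(\ell^{-1},\ell|\xi|^2)\,|\hat f(\xi)|^2d\xi .$$
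For $f\in\dot H^{1/2}$ we have
$$b_f(\ell)\le\|f\|_{\dot H^{1/2}},\qquad \int_0^\infty b_f(\ell)^2\frac{d\ell}\ell=2\|f\|_{\dot H^{1/2}}^2,\qquad b_f(\ell')^2\le\max\Big(\frac\ell{\ell'},\frac{\ell'}\ell\Big)b_f(\ell)^2,\tag{2.4}$$
$$\|\delta_hf\|_2\le\Big(2+\frac{|h|}\ell\Big)\ell^{1/2}b_f(\ell),\qquad \ell\, b_f(\ell)^2\sim\int_{S^2}\|\delta_{\ell\theta}f\|_2^2\,d\theta,\tag{2.5}$$
$$\ell^{-1/2}\|f-f_\ell\|_2+\ell^{1/2}\big(\|\nabla f_\ell\|_2+\|f_\ell\|_6\big)+\ell^{3/2}\|\Delta f_\ell\|_2+\ell\|f_\ell\|_\infty\lesssim b_f(\ell).\tag{2.6}$$
These follow from Plancherel's theorem, together with Sobolev's inequality for the $L^6$ term and Cauchy–Schwarz in $\xi$ for the $L^\infty$ term. For a solution $U$ we write $b(t,\ell)=b_{U(t)}(\ell)$.

### Linear estimates

Let $w(t)=S(t)w_0-i\int_{t'}^tS(t-\tau)G(\tau)\,d\tau$ on an interval $J$ whose closure contains $t'$. We use the dispersive estimate $\|S(t)f\|_3\lesssim|t|^{-1/2}\|f\|_{3/2}$ and the Strichartz estimate [8]
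$$\|w\|_{\mathcal S(J)}:=\|w\|_{L^\infty L^2}+\|w\|_{L^4L^3}+\|w\|_{L^2L^6}\lesssim\|w_0\|_2+\|G\|_{L^{4/3}L^{3/2}}.\tag{2.7}$$
When the right side is finite, $w\in C(J;L^2)$. We also need a weighted version.

**Lemma 2.** For $J\subset(0,\infty)$ and $t'\in\bar J\subset[0,\infty]$,
$$\|w\|_{L^\infty L^2}+\|t^{-1/4}w\|_{L^2L^3}+\|t^{-1/8}w\|_{L^4L^{12/5}}\lesssim\|w_0\|_2+\|t^{1/4}G\|_{L^2L^{3/2}}.$$

*Proof.* The kernel $t^{-1/4}|t-\tau|^{-1/2}\tau^{-1/4}$ defines a bounded operator on $L^2(0,\infty)$, by Schur's test with the function $\tau^{-1/2}$. Together with the dispersive estimate, this bounds the Duhamel term in the second norm. For every subinterval $J'$ it also gives
$$\Big\|\int_{J'}S(-\tau)G\,d\tau\Big\|_2^2\lesssim\iint_{J'\times J'}\frac{\|G(t)\|_{3/2}\|G(\tau)\|_{3/2}}{|t-\tau|^{1/2}}\,dt\,d\tau\lesssim\|t^{1/4}G\|^2_{L^2(J';L^{3/2})}.$$
This bounds the first norm and, by duality, the second norm of $S(t)w_0$. Hölder's inequality bounds the third norm by the geometric mean of the first two. ∎

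## 3. Local theory

**Lemma 3.** There is $\eta_0>0$ with the following property. Let $U$ be a solution on a compact interval $J\subset(0,\infty)$ such that
$$\min\big(\|t^{-1/2}U\|_{L^2(J;L^3)},\ \|t^{-1/2}U\|_{L^{4/3}(J;L^6)}\big)\le\eta_0.\tag{3.1}$$
Then for all $t,t'\in J$, $h\in\mathbb R^3$ and $\ell>0$,
$$\|\delta_hU\|_{\mathcal S(J)}\lesssim\|\delta_hU(t')\|_2,\qquad b(t,\ell)\sim b(t',\ell).\tag{3.2}$$

*Proof.* Since $\delta_hU(t')\in L^2$ and $F(U)\in L^\infty L^{3/2}$, estimate (2.7) shows that $\|\delta_hU\|_{\mathcal S(J)}$ is finite. We have
$$|\delta_hF(U)|\lesssim\big(|U|+|U(\cdot+h)|\big)|\delta_hU|.\tag{3.3}$$
By Hölder's inequality and (3.1), $\|t^{-1/2}\delta_hF(U)\|_{L^{4/3}L^{3/2}}\lesssim\eta_0\|\delta_hU\|_{\mathcal S(J)}$. For small $\eta_0$, this term is absorbed in (2.7). The second assertion follows from the first and (2.5). ∎

**Lemma 4.** There is $\eta_1>0$ with the following property. Let $t_0\in(0,\infty)$ and $f\in\dot H^{1/2}$, and let $J\subset[t_0/2,2t_0]$ be a compact interval containing $t_0$. Suppose that
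$$\sup_{t\in J}\|S(t-t_0)f\|_3\le M,\qquad M^2|J|\le\eta_1t_0.$$
Then there is a solution on $J$ with $U(t_0)=f$, and it satisfies (3.2). Moreover, two solutions on an interval in $(0,\infty)$ that agree at one time agree throughout.

*Proof.* By the dispersive estimate,
$$\Big\|\int_{t_0}^tS(t-\tau)\tau^{-1/2}\big(F(U)-F(V)\big)d\tau\Big\|_{L^\infty L^3}\lesssim\Big(\frac{|J|}{t_0}\Big)^{1/2}\big(\|U\|_{L^\infty L^3}+\|V\|_{L^\infty L^3}\big)\|U-V\|_{L^\infty L^3}.$$
Applied on short intervals, this proves uniqueness. For small $\eta_1$, it also gives a fixed point $U$ of Duhamel's formula with $\|U\|_{L^\infty(J;L^3)}\le2M$, and this fixed point satisfies (3.1).

By (2.7), both $U-S(t-t_0)f$ and $\delta_hU$ belong to $C(J;L^2)$. The proof of Lemma 3 gives $\sup_J\|\delta_hU\|_2\lesssim\|\delta_hf\|_2$. Dominated convergence with respect to $\mu$ now shows that $U\in C(J;\dot H^{1/2})$. ∎

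We may always take $M=C\|f\|_{\dot H^{1/2}}$. Hence a solution that stays bounded in $\dot H^{1/2}$ up to a time in $(0,\infty)$ extends past that time.

To treat the times $0$ and $\infty$, we use the Banach space $X(I)$ with norm
$$\|U\|_{X(I)}^4=\|t^{-1/8}U\|_{L^4(I;L^4)}^4+\Big(\int\|t^{-1/8}\delta_hU\|_{L^4(I;L^{12/5})}^2\,d\mu(h)\Big)^2.$$
For $f\in L^3$, the embedding $\dot B^{1/2}_{12/5,2}\subset L^4$ reads $\|f\|_4^2\lesssim\int\|\delta_hf\|_{12/5}^2\,d\mu$. By Minkowski's inequality, the second term in the norm therefore controls the first whenever $U$ takes values in $L^3$.

Minkowski's inequality also shows that $\|U\|_{X(I)}^4$ is superadditive in $I$. For $U\in X(I)$, the norm over a subinterval depends continuously on its endpoints in $[0,\infty]$, by dominated convergence.

**Lemma 5.** Let $I\subset[0,\infty]$ be a closed interval and let $t_0\in I$. For $U\in X(I)$, the integral
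$$\mathcal N(U)(t)=\int_{t_0}^tS(t-\tau)\tau^{-1/2}F(U)\,d\tau$$
converges in $\dot H^{1/2}$, and its profile is continuous on $I$. Moreover, $\|S(t)f\|_{X(I)}\lesssim\|f\|_{\dot H^{1/2}}$ and
$$\|\mathcal N(U)-\mathcal N(V)\|_{X(I)\cap L^\infty\dot H^{1/2}}\lesssim\big(\|U\|_{X(I)}+\|V\|_{X(I)}\big)\|U-V\|_{X(I)}.\tag{3.4}$$
For every $t_0\in[0,\infty]$ and $f\in\dot H^{1/2}$, there is a solution with $\tilde U(t_0)=f$ on a neighbourhood of $t_0$ in $[0,\infty]$.

*Proof.* Write $\delta_hF(U)=\int_0^1F'(U+\theta\delta_hU)\,\delta_hU\,d\theta$ and put $W=U-V$. Since $F'$ is Lipschitz,
$$|\delta_h(F(U)-F(V))|\lesssim\big(|U|+|U(\cdot+h)|\big)|\delta_hW|+\big(|W|+|W(\cdot+h)|\big)|\delta_hV|.$$
Hölder's inequality with $\frac23=\frac14+\frac5{12}$ gives
$$\Big(\int\|t^{-1/4}\delta_h(F(U)-F(V))\|_{L^2L^{3/2}}^2\,d\mu\Big)^{1/2}\lesssim\big(\|U\|_X+\|V\|_X\big)\|W\|_X.\tag{3.5}$$

For $0<t_1<t_2<\infty$ in $I$, the integral $\int_{t_1}^{t_2}S(-\tau)\tau^{-1/2}F(U)\,d\tau$ belongs to $L^2$. By Lemma 2 and (3.5) with $V=0$, its $\dot H^{1/2}$ norm is $O(\|U\|_{X([t_1,t_2])}^2)$. This proves convergence and continuity. Lemma 2, applied to differences and combined with (3.5), gives the two asserted estimates.

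Finally, $\|S(t)f\|_{X(I)}\to0$ as $I$ shrinks to $t_0$. For a small enough neighbourhood $I$, the map $U\mapsto S(t)f-i\mathcal N(U)$ is thus a contraction on a small ball of $X(I)$. ∎

## 4. Reduction to the scale $\sqrt t$

For a solution on $I\subset(0,\infty)$, set
$$m(t)=b(t,\sqrt t),\qquad Z(I)=\|t^{-1/4}U\|_{L^2(I;L^6)}.$$

**Proposition 6.** Suppose that $A\ge1$ and
$$\sup_Im(t)^2+\int_Im(t)^2\frac{dt}t\le A^2.\tag{4.1}$$
Then $Z(I)^2\lesssim A^6$, and for all $t'\in I$ and $h\in\mathbb R^3$,
$$\sup_{t\in I}\|\delta_hU(t)\|_2\le e^{CA^6}\|\delta_hU(t')\|_2.\tag{4.2}$$
In particular, $U$ is bounded in $\dot H^{1/2}$ on $I$.

*Proof.* We may assume that $I$ is compact. Then $U\in L^2(I;L^6)$, by (2.7) and the inclusion $\dot H^{1/2}\subset L^2+\dot H^1$.

Let $J=[t_1,t_2]\subset I$ satisfy $|J|\le\eta_2A^{-4}t_1$, where $\eta_2\le1$ is a small constant. Fix $t'\in J$ and put $\ell=\sqrt{t'}$. Suppose that (3.1) holds on a compact subinterval $J'\subset J$ containing $t'$. Write
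$$U=U_\ell-\int\rho(y)\,\delta_{\ell y}U\,dy.$$
By (2.5), (2.6) and (3.2),
$$\|U\|_{L^2(J';L^6)}\lesssim\big(|J|^{1/2}\ell^{-1/2}+\ell^{1/2}\big)m(t')\lesssim t_1^{1/4}m(t').\tag{4.3}$$
For small $\eta_2$, it follows that
$$\|t^{-1/2}U\|_{L^{4/3}(J';L^6)}\le C(|J|/t_1)^{1/4}A\le\eta_0/2.$$
A continuity argument in $J'$ shows that (4.3) holds with $J'=J$. Since $t'$ was arbitrary, $Z(J)\lesssim\inf_Jm$.

If $|J|=\eta_2A^{-4}t_1$, this gives $Z(J)^2\lesssim A^4\int_Jm^2\,dt/t$. Partition $I$ into such intervals and at most one shorter interval. Summing gives $Z(I)^2\lesssim A^6+A^2$.

Next, (3.3) gives, on every subinterval $I'$,
$$\|t^{-1/4}\delta_hF(U)\|_{L^2(I';L^{3/2})}\lesssim Z(I')\,\|\delta_hU\|_{L^\infty(I';L^2)}.\tag{4.4}$$
Divide $I$ into $O(A^6)$ intervals on which $Z$ is a small absolute constant. By Lemma 2 and (4.4), $\|\delta_hU(t)\|_2$ varies by at most a constant factor on each of them. This proves (4.2). ∎

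It remains to prove (4.1) in each time direction.

## 5. Forward in time

**Proposition 7.** Let $t_0\in(0,\infty)$ and $\|f\|_{\dot H^{1/2}}\le B$. The solution with $U(t_0)=f$ exists on $[t_0,\infty)$ and satisfies (4.1) there with $A=Ce^{CB^2}$.

*Proof.* On the maximal forward interval of existence, put
$$V(t)=e^{t\Delta}f,\qquad W=U-V,\qquad a(t)=b_f(\sqrt t).$$
The functions $U-S(t-t_0)f$, $S(t-t_0)f-f$ and $f-V$ are continuous in $L^2$. Hence $W$ is continuous in $L^2\cap L^3$. It satisfies
$$i\partial_tW+\tfrac12\Delta W=t^{-1/2}|U|U-(i+\tfrac12)\Delta V.$$
The right side is continuous in $L^{3/2}+L^2$, so the usual identity for $\frac d{dt}\|W\|_2^2$ is justified by mollifying in $x$. Since
$$|\operatorname{Im}(|U|U\overline W)|=|U|\,|\operatorname{Im}(V\overline W)|\le|V||W|^2+|V|^2|W|,$$
the function $\|W\|_2$ is locally Lipschitz and satisfies, almost everywhere,
$$\frac d{dt}\|W\|_2\le t^{-1/2}\|V\|_\infty\|W\|_2+t^{-1/2}\|V\|_3\|V\|_6+2\|\Delta V\|_2.$$

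Let $y=t^{-1/4}\|W\|_2$ and $\sigma=\log t$. We use $\|V\|_3\lesssim B$ and (2.6) with $\ell=\sqrt t$ to obtain
$$\frac{dy}{d\sigma}\le\big(-\tfrac14+Ca\big)y+C(1+B)a\le\big(-\tfrac18+C'a^2\big)y+C(1+B)a.$$
At $\sigma_0=\log t_0$ we have $y\lesssim B$, and (2.4) gives $\int_{\mathbb R}a^2\,d\sigma\lesssim B^2$. Gronwall's inequality yields
$$y(\sigma)\lesssim e^{CB^2}\Big(Be^{-(\sigma-\sigma_0)/8}+(1+B)\int_{\sigma_0}^\sigma e^{-(\sigma-\sigma')/8}\,a\,d\sigma'\Big).$$
By Young's inequality, $y$ is bounded by $Ce^{CB^2}$ in both $L^\infty(d\sigma)$ and $L^2(d\sigma)$.

Finally, $m(t)\le b_{V(t)}(\sqrt t)+b_{W(t)}(\sqrt t)\le a+y$, which proves (4.1). By Proposition 6, the solution is bounded in $\dot H^{1/2}$. By Lemma 4, it therefore exists on $[t_0,\infty)$. ∎

## 6. Backward in time

### The averaged energy

For a solution $U$, define
$$k(t,\ell)=\tfrac14\|\nabla U_\ell(t)\|_2^2,\qquad e(t,\ell)=k(t,\ell)+\frac1{3\sqrt t}\|U_\ell(t)\|_3^3.$$
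The heat semigroup is a contraction on $L^2$ and $L^3$, so $e$ is nonincreasing in $\ell$. For $L\ge1$, put $\lambda=\sqrt t/L$ and
$$\mathcal E(t,L)=\int_0^\lambda e(t,\ell)\big(1-(\ell/\lambda)^{1/4}\big)\,d\ell,$$
$$\mathcal H(t,L)=\int_0^\lambda e(t,\ell)(\ell/\lambda)^{1/4}\,d\ell,\qquad \mathcal D(t,L)=\int_0^\lambda k(t,\ell)(\ell/\lambda)^{1/4}\,d\ell.$$
These quantities are nonnegative, and $\mathcal D\le\mathcal H$. For fixed $L$, they are invariant under the scaling (2.3).

**Lemma 8.** At each time,
$$\mathcal E(t,L)\lesssim\|U\|_{\dot H^{1/2}}^2+L^{-1}\|U\|_{\dot H^{1/2}}^3,\tag{6.1}$$
$$\mathcal E(t,2L)\le\mathcal E(t,L)-c\,\mathcal H(t,L),\tag{6.2}$$
$$\|U-U_\lambda\|_{\dot H^{1/2}}^2\lesssim\mathcal E,\qquad\lambda\|\nabla U_\lambda\|_2^2+L^{-1}\|U_\lambda\|_3^3\lesssim\mathcal H,\tag{6.3}$$
$$\mathcal D\sim\int_0^1b(t,\lambda z)^2z^{-3/4}\,dz,\qquad b(t,\ell)^2\lesssim(\lambda/\ell)^{1/4}\,\mathcal D\quad(0<\ell\le\lambda).\tag{6.4}$$

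*Proof.* Estimate (6.1) follows from $\int_0^\infty k\,d\ell=c\|U\|^2_{\dot H^{1/2}}$ and $\|U_\ell\|_3\lesssim\|U\|_{\dot H^{1/2}}$.

For (6.2), compare the two weights and then use the monotonicity of $e$:
$$\mathcal E(t,L)-\mathcal E(t,2L)\ge(2^{1/4}-1)\int_0^{\lambda/2}e(t,\ell)(\ell/\lambda)^{1/4}\,d\ell\ge(2^{1/4}-1)\,2^{-5/4}\,\mathcal H(t,L).$$

For (6.3), note that
$$\mathcal E\gtrsim\int_0^{\lambda/2}k\,d\ell\sim\int|\xi|\min(1,\lambda|\xi|)\,|\hat U|^2\,d\xi\ge\|U-U_\lambda\|_{\dot H^{1/2}}^2,$$
and that $\mathcal H\ge\frac45\lambda\, e(t,\lambda)$ by monotonicity.

By Plancherel's theorem, both sides of the equivalence in (6.4) are comparable to
$$\int|\xi|\min\big(\lambda|\xi|,(\lambda|\xi|)^{-1/4}\big)|\hat U|^2\,d\xi.$$
To get the last bound in (6.4), restrict the $z$-integral to $\ell/2\le\lambda z\le\ell$ and use (2.4). ∎

### The commutator

Put $\psi=\rho+|\nabla\rho|$ and
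$$\gamma(t,\ell)^2=\int\psi(y)\,\|\delta_{\ell y}U(t)\|_3^2\,dy.$$

**Lemma 9.** We have $\partial_te(t,\ell)=-\frac16t^{-3/2}\|U_\ell\|_3^3+R(t,\ell)$, where
$$|R|\lesssim t^{-1/2}\ell^{-2}\gamma^3+t^{-1}\ell^{-1}b^2\gamma^2.\tag{6.5}$$
Moreover,
$$\big|\partial_\ell\|U_\ell\|_3^3\big|\lesssim\ell^{-1}b^3.\tag{6.6}$$
Here $b$ and $\gamma$ are evaluated at $(t,\ell)$.

*Proof.* Put
$$v=U_\ell,\qquad\Gamma=(F(U))_\ell-F(v),\qquad\Lambda=-\tfrac12\Delta v+t^{-1/2}F(v).$$
Then $i\partial_tv=\Lambda+t^{-1/2}\Gamma$. Because of the mollification, $\partial_tv$ and $\nabla v$ are continuous in time with values in every $H^n$. Also $v$ is continuous in $L^3\cap L^\infty$, and $\Gamma\in H^1$. We may therefore differentiate $e$, which gives the stated identity with
$$R=\operatorname{Re}\int\overline\Lambda\,\partial_tv\,dx=t^{-1/2}\operatorname{Im}\int\overline\Lambda\,\Gamma\,dx.$$
Integrating by parts, we get
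$$|R|\le t^{-1/2}\|\nabla v\|_3\|\nabla\Gamma\|_{3/2}+t^{-1}\|v\|_6^2\|\Gamma\|_{3/2}.\tag{6.7}$$

Since $\int\rho=1$ and $\int\nabla\rho=0$,
$$v-U=\int\rho(y)\,\delta_{\ell y}U\,dy,\qquad\nabla v=-\ell^{-1}\int\nabla\rho(y)\,\delta_{\ell y}U\,dy.$$
Hence $\|v-U\|_3+\ell\|\nabla v\|_3\lesssim\gamma$.

Now consider the Taylor remainder
$$Q_y(x)=F(U(x+\ell y))-F(v(x))-F'(v(x))\big[U(x+\ell y)-v(x)\big].$$
Since $F'$ is Lipschitz, $\|Q_y\|_{3/2}\lesssim\|\delta_{\ell y}U\|_3^2+\gamma^2$. Since $\rho$ is real and $F'(v(x))$ is real-linear,
$$\Gamma=\int\rho(y)\,Q_y\,dy,\qquad\nabla\Gamma=\nabla(F(U))_\ell-F'(v)\nabla v=-\ell^{-1}\int\nabla\rho(y)\,Q_y\,dy.$$
Therefore $\|\Gamma\|_{3/2}+\ell\|\nabla\Gamma\|_{3/2}\lesssim\gamma^2$. Inserting these bounds and $\|v\|_6^2\lesssim\ell^{-1}b^2$ into (6.7) proves (6.5).

Finally, $\partial_\ell v=2\ell\Delta v$. Integration by parts gives $|\partial_\ell\|v\|_3^3|\lesssim\ell\|v\|_\infty\|\nabla v\|_2^2$, and (6.6) follows from (2.6). ∎

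### One step backward

**Lemma 10.** There are absolute constants $\eta,\varepsilon\in(0,\frac12]$ with the following property. Let $U$ be a solution defined at a time $t_1\in(0,\infty)$, let $L\ge1$, and suppose that
$$\mathcal E(t_1,L)\le L^{2/3},\qquad\mathcal H(t_1,L)\le\varepsilon.$$
Then $U$ extends to $J=[t_2,t_1]$, where $t_2=(1-\eta L^{-2/3})t_1$, and
$$\mathcal E(t_2,L)+c\int_J\mathcal D(t,L)\frac{dt}t\le\mathcal E(t_1,L),\qquad\sup_{t\in J}\mathcal D(t,L)\lesssim1.\tag{6.8}$$

*Proof.* By scaling, we may take $t_1=1$. Write
$$T=|J|=\eta L^{-2/3},\qquad f=U(1),\qquad\beta(\ell)=b_f(\ell),\qquad D=\mathcal D(1,L)\le\varepsilon.$$
The implicit constants below do not depend on $\eta$ or $\varepsilon$.

*Step 1: existence on $J$.* We have $\|(S(\tau)-1)g\|_{\dot H^{1/2}}\lesssim|\tau|^{1/4}\|\nabla g\|_2$. Thus, for $|\tau|\le L^{-2/3}$, Sobolev's inequality and (6.3) give
$$\|S(\tau)f\|_3\lesssim\|f_{1/L}\|_3+|\tau|^{1/4}\|\nabla f_{1/L}\|_2+\|f-f_{1/L}\|_{\dot H^{1/2}}\lesssim L^{1/3}+L^{-1/6}L^{1/2}+L^{1/3}.$$
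Fix $\eta$ so small that Lemma 4 applies on $J$ with $M=CL^{1/3}$. The solution then exists on $J$ and satisfies (3.2).

On $J$ we have $1/(\sqrt2L)\le\lambda(t)\le1/L$. By (3.2), (2.4) and (6.4), for $t\in J$,
$$b(t,\ell)\sim\beta(\ell),\qquad\mathcal D(t,L)\sim D,\qquad\beta(\ell)^2\lesssim(L\ell)^{-1/4}D\quad(0<\ell\le1/L).\tag{6.9}$$
This proves the second assertion of (6.8). By Minkowski's inequality, (3.2) and (2.5), we also have
$$\|\gamma(\cdot,\ell)\|_{L^4(J)}^2\le\int\psi(y)\,\|\delta_{\ell y}U\|_{L^4(J;L^3)}^2\,dy\lesssim\ell\,\beta(\ell)^2.\tag{6.10}$$

*Step 2: the commutator error.* By (6.5), (6.9), (6.10) and Hölder's inequality in time,
$$\int_J|R(t,\ell)|\,dt\lesssim T^{1/4}\ell^{-1/2}\beta(\ell)^3+T^{1/2}\beta(\ell)^4.$$
We integrate in $\ell$ using (6.9). The resulting singularities $\ell^{-7/8}$ and $\ell^{-1/2}$ are integrable, so
$$\int_0^{1/L}\!\!\int_J|R|\,dt\,d\ell\lesssim T^{1/4}L^{-1/2}D^{3/2}+T^{1/2}L^{-1}D^2\lesssim\eta^{-3/4}\,T\,D^{3/2}.\tag{6.11}$$
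The last step uses $T^{1/4}L^{-1/2}=\eta^{-3/4}T$, $T^{1/2}L^{-1}\le\eta^{-1/2}T$ and $D\le1$.

*Step 3: the energy identity.* For fixed $\ell$, the weight $\omega(t,\ell)=\big(1-(\ell/\lambda(t))^{1/4}\big)_+$ is Lipschitz in $t$. Almost everywhere,
$$t\,\partial_t\omega=\tfrac18(\ell/\lambda)^{1/4}\,\mathbf 1_{\ell<\lambda}.$$
Integrate $\partial_t(e\omega)$ first in $t$ and then in $\ell$. All terms are absolutely integrable, by (6.9), (6.11) and $U\in L^\infty(J;L^3)$. Lemma 9 gives
$$\mathcal E(1,L)-\mathcal E(t_2,L)=\int_J\Big(\tfrac18\mathcal D(t,L)+P(t)\Big)\frac{dt}t+\int_J\int_0^{\lambda(t)}R\,\omega\,d\ell\,dt,\tag{6.12}$$
where
$$P(t)=\frac1{3L}\int_0^1\|U_{\lambda z}(t)\|_3^3\,\Big(\tfrac18z^{1/4}-\tfrac12\big(1-z^{1/4}\big)\Big)\,dz.$$
The weight in $P$ has integral $\frac18\cdot\frac45-\frac12\cdot\frac15=0$. We may therefore replace $\|U_{\lambda z}\|_3^3$ by $\|U_{\lambda z}\|_3^3-\|U_\lambda\|_3^3$. By (6.6) and (6.9),
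$$\big|\|U_{\lambda z}\|_3^3-\|U_\lambda\|_3^3\big|\lesssim\int_{\lambda z}^\lambda\beta(\ell)^3\frac{d\ell}\ell\lesssim z^{-3/8}D^{3/2}.$$
Hence $|P(t)|\lesssim D^{3/2}$.

Combining this with (6.9), (6.11) and (6.12), we obtain
$$\mathcal E(1,L)-\mathcal E(t_2,L)\ge TD\big(c-C\eta^{-3/4}\varepsilon^{1/2}\big).$$
Choose $\varepsilon$ so that the bracket is at least $c/2$. Since $TD\sim\int_J\mathcal D\,dt/t$, this proves (6.8). ∎

### Iteration

**Proposition 11.** Let $t_0\in(0,\infty)$ and $\|f\|_{\dot H^{1/2}}\le B$. The solution with $U(t_0)=f$ exists on $(0,t_0]$ and satisfies (4.1) there with $A=Ce^{CB^2}$.

*Proof.* Put $E_0=C_0(1+B^2)$ and $L_0=E_0^{3/2}$. If $C_0$ is large enough, (6.1) gives $\mathcal E(t_0,L_0)\le E_0$.

We define pairs $(t_n,L_n)$ inductively, keeping $\mathcal E(t_n,L_n)\le E_0\le L_n^{2/3}$.

* If $\mathcal H(t_n,L_n)>\varepsilon$, set $(t_{n+1},L_{n+1})=(t_n,2L_n)$. By (6.2), $\mathcal E$ decreases by at least $c\varepsilon$.
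* Otherwise, set $(t_{n+1},L_{n+1})=\big((1-\eta L_n^{-2/3})t_n,\,L_n\big)$. By Lemma 10, the solution extends to $t_{n+1}$, and $\mathcal E$ decreases by at least $c\int_{t_{n+1}}^{t_n}\mathcal D(t,L_n)\,dt/t$.

Since $\mathcal E\ge0$, the first alternative occurs at most $E_0/(c\varepsilon)$ times. Therefore
$$L_n\le L_*:=2^{E_0/(c\varepsilon)}L_0\le Ce^{CB^2}.$$
Every other step multiplies the time by a factor at most $1-\eta L_*^{-2/3}$. Thus $t_n\to0$, and the solution exists on $(0,t_0]$.

On each interval $[t_{n+1},t_n]$ produced by the second alternative, (2.4) and (6.4) give
$$m(t)^2\le L_n\,b\big(t,\sqrt t/L_n\big)^2\lesssim L_*\,\mathcal D(t,L_n).$$
By (6.8), $\sup m^2\lesssim L_*$. Summing the decrements of $\mathcal E$ gives $\int_0^{t_0}m^2\,dt/t\lesssim L_*E_0$. ∎

## 7. Proof of Theorem 1

**Global extension and bounds.** Let $U$ be a solution of (2.2) defined at some $t'\in(0,\infty)$, and let $B=\|\tilde U(t')\|_{\dot H^{1/2}}$. By Propositions 7 and 11 and the uniqueness in Lemma 4, $U$ extends to $(0,\infty)$ and satisfies (4.1) with $A=Ce^{CB^2}$. Proposition 6 gives
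$$Z((0,\infty))^2\le Ce^{CB^2},\qquad\sup_t\|\delta_h\tilde U(t)\|_2\le K\|\delta_h\tilde U(t')\|_2,\qquad K=\exp\big(Ce^{CB^2}\big).\tag{7.1}$$
Lemma 2 and (4.4) then give
$$\big\|\delta_h\big(\tilde U(t_2)-\tilde U(t_1)\big)\big\|_2\lesssim K\,Z([t_1,t_2])\,\|\delta_h\tilde U(t')\|_2\tag{7.2}$$
for $t_1<t_2$, as well as
$$\|U\|_{X((0,\infty))}\lesssim\big(1+KZ((0,\infty))\big)B.\tag{7.3}$$

Squaring (7.2) and integrating against $\mu$ shows that $\tilde U(t)$ is Cauchy in $\dot H^{1/2}$ both as $t\to0$ and as $t\to\infty$. Thus $U$ is a solution on $[0,\infty]$. Each $\delta_h$ is bounded from $\dot H^{1/2}$ to $L^2$, so we may pass to the limit in $t'$. Hence (7.1)–(7.3) hold for every $t'\in[0,\infty]$.

Together with Lemma 5, this shows that every datum at every time $t_0\in[0,\infty]$ has a solution on $[0,\infty]$. It also shows that every solution on a nondegenerate subinterval extends to $[0,\infty]$ and obeys these bounds.

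**Uniqueness and Lipschitz dependence.** Let $U$ and $V$ be solutions on $[0,\infty]$ whose profiles at $t_0$ have norm at most $B$. By (7.3) and superadditivity, we can divide $[0,\infty]$ into intervals on which $\|U\|_X+\|V\|_X$ is a small absolute constant. The number of intervals is bounded in terms of $B$, and we may take $t_0$ to be one of the endpoints.

On each such interval $I$, and for each $t_*\in I$, Duhamel's formula and Lemma 5 give
$$\|U-V\|_{X(I)}+\sup_I\|\tilde U-\tilde V\|_{\dot H^{1/2}}\le C\|\tilde U(t_*)-\tilde V(t_*)\|_{\dot H^{1/2}}+\tfrac12\|U-V\|_{X(I)}.$$
Iterating outward from $t_0$, we obtain
$$\sup_{[0,\infty]}\|\tilde U-\tilde V\|_{\dot H^{1/2}}\le C(B)\,\|\tilde U(t_0)-\tilde V(t_0)\|_{\dot H^{1/2}}.$$
In particular, uniqueness also holds for data prescribed at $0$ or $\infty$.

**Parts (a), (b) and (c).** By (2.1), we have proved (a) and (b) for (1.1) on $[0,\infty]$. The symmetry $u(t)\mapsto\overline{u(-t)}$ gives them on $[-\infty,0]$. Joining the two halves at $t=0$ gives them on $[-\infty,\infty]$. The assertions about $\Omega_\pm$ follow because, for any two times, the maps $\tilde u(t_0)\mapsto\tilde u(t_1)$ and $\tilde u(t_1)\mapsto\tilde u(t_0)$ are inverse to each other.

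Since $\|U(t)\|_6=t^{-1}\|u(1/t)\|_6$, we have
$$Z((0,\infty))^2=\int_0^\infty t^{1/2}\|u(t)\|_6^2\,dt.$$
Part (c) now follows from (7.1).

**Part (d).** For $f\in\dot H^{1/2}$, allowing infinite values, we have
$$\|f\|_2^2=\sup_\ell\ell\, b_f(\ell)^2,\qquad\|\nabla f\|_2^2=\sup_\ell\ell^{-1}b_f(\ell)^2,\qquad\|f\|_{\dot H^s}^2=c_s\int_0^\infty\ell^{-2s}b_f(\ell)^2\,d\ell\quad(0<s<1).$$
By (2.5), estimate (7.2) therefore implies, for $0\le s\le1$,
$$\|\tilde U(t_2)-\tilde U(t_1)\|_{\dot H^s}\lesssim K\,Z([t_1,t_2])\,\|\tilde U(t')\|_{\dot H^s}.$$
So if $\tilde U$ belongs to $\dot H^s$ at one time, then $\tilde U\in C([0,\infty];\dot H^s)$. With (2.1) and time reversal, this proves the first assertion of (d). The second follows because $\Sigma^s=L^2\cap\dot\Sigma^s\subset\dot\Sigma^{1/2}$ for $s\ge\frac12$.

**Part (e).** The function $U$ is bounded in $L^3$, so $t^{-1/2}F(U)\in L^{4/3}((0,T);L^{3/2})$ for every finite $T$. By (2.7), $\tilde U-\tilde U(0)\in C([0,\infty);L^2)$. Interpolating with $\dot H^{1/2}$ and using (2.1) gives (e). ∎
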